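\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\gn}{\mathfrak n}
\newcommand{\gv}{\mathfrak v}
\newcommand{\gz}{\mathfrak z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\pd}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\n}{\nabla}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\re}{Re}

\title{Pluriclosed flow on compact nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
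We determine the long-time behaviour of the pluriclosed flow on a compact complex nilmanifold for every initial pluriclosed metric, with no symmetry assumption. The solution becomes invariant at the rate $e^{-\kappa\sqrt t}$ and is asymptotic to an expanding soliton which depends only on the initial Aeppli class. In complex dimension two this proves the conjectured behaviour of the flow on Kodaira surfaces.
\end{abstract}

\maketitle

\section{Introduction}

On a non-K\"ahler Hermitian manifold $(M,J,h)$ the Levi-Civita connection does not preserve $J$, and parabolic flows of Hermitian metrics are more naturally built from the Chern connection. In \cite{ST} Streets and Tian used its second Ricci tensor $S$ and a quadratic expression $Q$ in its torsion to define the Hermitian curvature flows
$$h_t'=-S+Q .$$
One choice of $Q$ gives the flow of Ustinovskiy \cite{U}, which preserves Griffiths non-negativity. Another gives the \emph{pluriclosed flow} \cite{ST2}, which preserves the condition $\pd\pb\omega=0$ and has been proposed as a way to geometrize complex surfaces \cite{S2}.

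Much of what is known about the limits of these flows comes from invariant metrics on homogeneous spaces, where the equation is an ODE. For Ustinovskiy's flow on homogeneous torus bundles over Hermitian symmetric spaces, Panelli and Podest\`a \cite{PP} separated the evolution of the base from that of the fiber, and used this to describe the collapse and the convergence to static metrics. For the pluriclosed flow, Boling \cite{B} treated locally homogeneous surfaces. Enrietti, Fino and Vezzoni \cite{EFV2} proved that invariant solutions on nilmanifolds exist for all positive times, and Arroyo and Lafuente \cite{AL} showed that they approach expanding solitons.

These computations raise the question whether the invariant solutions describe all the others. For the pluriclosed flow this is so on tori \cite{S1} and on compact Lie groups \cite{GJS,L}, where every solution converges to a fixed point. Streets has also recently proved convergence of the normalized flow to the K\"ahler--Einstein metric when $c_1<0$ \cite{S5}. On a nilmanifold which is not a torus the invariant solutions collapse instead. There, long-time existence for arbitrary initial data was proved by Garcia-Fernandez, Jordan and Streets \cite{GJS} for Kodaira surfaces and by Fusi, Stanfield and Vezzoni \cite{FSV} in every dimension. On a Kodaira surface, $(M,h_t/t)$ is expected to converge to a point (see \cite[\S1]{GJS} and the conjectural picture in \cite{S2}), and Streets \cite{S3} confirmed this for initial metrics invariant under the torus action. As far as we know, the behaviour of a general solution had not been determined on any nilmanifold other than a torus.

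In this work we determine it on all of them. A nilmanifold with an invariant complex structure and a pluriclosed metric is a principal torus bundle over a complex torus $B$. We prove that \emph{every} solution $h_t$ differs from an invariant metric by $O(e^{-\kappa\sqrt t})$ in all $C^j$ norms. This invariant metric is constant in time along the fibers, while on the base it equals $\sqrt t\,H_*+O(1)$. The flat metric $H_*$ is found by solving a finite dimensional concave maximization problem, and it depends only on the Aeppli class of the initial metric. It follows that the curvature is $O(1/t)$, that $(M,h_t/\sqrt t)$ converges to $(B,H_*)$ and $(M,h_t/t)$ to a point, and that on the universal cover the blow-down of the flow is an expanding soliton.

The main difficulty is to show that the base expands at every point, and at the right rate. We obtain this from a family of subsolutions of the heat equation (Lemma \ref{harnack}), modelled on Streets' monotonicity of the generalized scalar curvature \cite{S4}. The nilpotent structure then gives bounds for the generalized metric of \cite{S1,JS,GJS} which are sharp up to a factor $t^\varepsilon$. As a result the solution varies on the length scale $t^{1/2}$ while the diameter is only about $t^{1/4}$, and this forces it to become invariant.

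Section 2 collects the facts we need on nilmanifolds and on the flow. Section 3 contains the evolution equations. The estimates are carried out in Section 4, and their outcome is stated in Theorem \ref{Main} and Proposition \ref{GH}.

\subsection*{Notation} Gothic letters denote Lie algebras and a prime denotes the time derivative. For a tensor or a matrix $B_{i\bar j}$ we put $B^*_{i\bar j}:=\overline{B_{j\bar i}}$. Constants $C$ may change from line to line. They may depend on the initial metric, but not on the point or on the time.

\section{Preliminaries}

Let $M$ be a compact complex manifold of complex dimension $n$ and let $h$ be a Hermitian metric, with Chern connection $\n$ and curvature $R$. In holomorphic coordinates we set
$$T_{ik\bar l}=\pd_ih_{k\bar l}-\pd_kh_{i\bar l},\qquad T_{ik}^p=h^{p\bar l}T_{ik\bar l},\qquad \theta_i=h^{k\bar l}T_{ik\bar l},$$
$$S_{i\bar j}=h^{k\bar l}R_{k\bar li\bar j},\qquad Q_{i\bar j}=h^{k\bar l}h^{p\bar q}T_{ik\bar q}\overline{T_{jl\bar p}},\qquad |T|^2=h^{i\bar j}Q_{i\bar j}.$$
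We view $T$ as the $(2,1)$-form $\pd(h_{k\bar l}\,dz^k\wedge d\bar z^l)$, so that $h$ is pluriclosed when $\pb T=0$. For a $(1,0)$-form $\eta$ we write
$$(D\eta)_{i\bar j}:=\pd_{\bar j}\eta_i,\qquad \dv\eta:=h^{i\bar j}(D\eta)_{i\bar j}.$$
Two pluriclosed metrics have the same Aeppli class when they differ by some $D\eta+(D\eta)^*$. In expressions such as $|\n\eta|$, only the $(1,0)$-part of the connection is meant. The pluriclosed flow is
\begin{equation}\label{flow}
h'=\cK(h):=-S+Q .
\end{equation}
By \cite{ST2} it has a unique maximal solution for every pluriclosed initial metric $h_o$. The solution is pluriclosed and satisfies
\begin{equation}\label{flow2}
h'_{i\bar j}=\pd_i\pd_{\bar j}\log\det h-(D\theta)_{i\bar j}-(D\theta)^*_{i\bar j}.
\end{equation}

From now on $M=\Gamma\backslash N$, where $N$ is a simply connected non-abelian nilpotent Lie group with a left-invariant complex structure and $\Gamma$ is a lattice. A tensor on $M$ is called invariant when its lift to $N$ is left-invariant. Let $\mu$ be the probability measure given by an invariant volume form. Averaging the components of a tensor in an invariant frame with respect to $\mu$ defines a projection $\av$ onto the invariant tensors. Invariant vector fields are divergence free, so $\av$ commutes with $\pd$ and $\pb$.

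We fix an arbitrary pluriclosed metric $h_o$ on $M$. Then $\av(h_o)$ is an invariant pluriclosed metric. By \cite{EFV,AN}, the existence of such a metric implies that the center $\gz$ of $\gn$ is $J$-invariant and that $[\gn,\gn]\subseteq\gz$. Hence $M$ is a holomorphic principal torus bundle over the complex torus $B:=N/(\Gamma\exp\gz)$. For such a bundle the inclusion of the invariant forms induces an isomorphism in Dolbeault cohomology \cite{CFGU}. Its inverse is then induced by $\av$.

Let $\gv$ be the orthogonal complement of $\gz$ for $\av(h_o)$. We choose unitary bases $X_1,\dots,X_m$ of $\gv^{1,0}$ and $Z_1,\dots,Z_r$ of $\gz^{1,0}$, with dual coframe $\zeta^a,\sigma^p$. The structure equations are
\begin{equation}\label{structure}
d\zeta^a=0,\qquad d\sigma^p=A^p-\Phi^p_{a\bar b}\,\zeta^a\wedge\bar\zeta^b,
\end{equation}
where the matrices $\Phi^p$ are constant and $A^p$ is a constant combination of the forms $\zeta^a\wedge\zeta^b$. Thus $D\sigma^p=\Phi^p$. For $c\in\C^r$ and a positive Hermitian $m\times m$ matrix $H$ we put
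$$\Phi(c):=\sum_p\big(c_p\Phi^p+\bar c_p\Phi^{p*}\big),\qquad h(H):=H_{a\bar b}\,\zeta^a\bar\zeta^b+\sum_p\sigma^p\bar\sigma^p .$$
In particular $\av(h_o)=h(I)$. The forms $\zeta^a$ are closed, so all the metrics $h(H)$ have the same torsion form $\hat T$ and are pluriclosed.

Let $h=h_t$ be the solution of \eqref{flow} starting at $h_o$. The wedge product of all the forms $\zeta^a,\sigma^p$ is a holomorphic volume form. If $L$ denotes the function $\log\det h$ computed in this coframe, then \eqref{flow2} becomes
\begin{equation}\label{gamma}
h'=D\gamma+(D\gamma)^*,\qquad \gamma:=\tfrac12\pd L-\theta .
\end{equation}

We next recall the generalized metric. The torsion form of $h_o$ is Dolbeault cohomologous to its average $\hat T$. By \eqref{flow2} we can therefore find $(2,0)$-forms $\beta=\beta_t$ with
$$T_{ik\bar l}=\hat T_{ik\bar l}+\pd_{\bar l}\beta_{ik},\qquad \beta_{ik}'=\pd_k\theta_i-\pd_i\theta_k .$$
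We give $\cQ:=T^{1,0}M\oplus\Lambda^{1,0}M$ the fixed holomorphic structure and the time dependent metric
$$\n_{\bar l}(V+\nu):=\pd_{\bar l}V+(\pd_{\bar l}\nu_k-V^i\hat T_{ik\bar l})\,dz^k,\qquad |V+\nu|^2_G:=|V|_h^2+|\nu+\iota_V\beta|_h^2 .$$
Then $\Lambda^{1,0}M$ is a holomorphic subbundle on which $G$ is the metric induced by $h$. Its second fundamental form has norm $|T|$. We denote the Chern connection of $G$ also by $\n$, its curvature by $R^G$, and we put $S^G:=h^{k\bar l}R^G_{k\bar l}$. Jordan and Streets \cite[Prop.~3.2]{JS} proved that
\begin{equation}\label{HYM}
G^{-1}G'=-S^G .
\end{equation}
They state this for $\hat T=0$, which is the general case locally. The global formulation is due to \cite{GJS}.

Finally we set $\Delta:=h^{i\bar j}\pd_i\pd_{\bar j}$ and $\Box:=\pd_t-\Delta$, and we denote by $\cI(F)$ the solution of $\Box u=F$ which vanishes at $t=0$. The maximum principle gives the following facts, which we will use repeatedly.
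\begin{itemize}
\item If $\Box u\le F$, then $u\le\max u(\cdot,0)+\cI(F)$.
\item If $\Box u\le0$, then $tu\le\cI(u)$, because $\Box(tu)\le u$.
\item If $F\ge0$ and $\varphi(t)\geq 0$ is non-decreasing, then $0\le\cI(\varphi F)\le\varphi\,\cI(F)$.
\end{itemize}

\section{The computation of the evolution equations}

We begin with the invariant metrics. Part b) of the next lemma is the algebraic reason why the whole base expands at a single rate.

\begin{lemma}\label{inv} We have:
\begin{itemize}
\item[a)] the form $\theta$ of the metric $h(H)$ is $-\sum_p\tr(H^{-1}\Phi^{p*})\,\sigma^p$;
\item[b)] if $c^o_p:=\overline{\tr\Phi^p}$, then $\Phi(c^o)$ is positive definite.
\end{itemize}
\end{lemma}

\begin{proof}
a) We identify a matrix $\Phi$ with the form $\Phi_{a\bar b}\,\zeta^a\wedge\bar\zeta^b$. By \eqref{structure} we have $\pd\bar\sigma^p=\Phi^{p*}$, hence
\begin{equation}\label{That}
\hat T=\sum_p\big(A^p\wedge\bar\sigma^p-\sigma^p\wedge\Phi^{p*}\big).
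\end{equation}
The claim follows by taking the trace.

b) The equation $\pb\hat T=0$ reads $\sum_p(A^p\wedge\bar A^p+\Phi^p\wedge\Phi^{p*})=0$. We evaluate it on $(X,Y,\bar X,\bar Y)$ with $X,Y\in\gv^{1,0}$ and obtain
$$2\re\sum_p\Phi^p(X,\bar X)\overline{\Phi^p(Y,\bar Y)}=\sum_p\Big(|A^p(X,Y)|^2+|\Phi^p(X,\bar Y)|^2+|\Phi^p(Y,\bar X)|^2\Big).$$
Summing over $Y=X_1,\dots,X_m$ gives $\Phi(c^o)(X,\bar X)\ge0$. If equality holds, then $X$ and $\bar X$ lie in the kernel of every $d\sigma^p$. In that case $X+\bar X\in\gz\cap\gv$, so $X=0$.
\end{proof}

We now turn to the solution $h_t$. Let $\mathcal E$ be a holomorphic vector bundle whose Hermitian metric evolves as in \eqref{HYM}. We will only need the trivial line bundle and $\End\cQ$. For an $\mathcal E$-valued $(1,0)$-form $\eta$ we define
$$(P\eta)_i:=h^{k\bar l}\big(\n_k\n_{\bar l}\eta_i-T_{ik}^p\n_{\bar l}\eta_p\big),\qquad (T\eta)_{p\bar k}:=h^{i\bar j}\,\overline{T_{jk\bar p}}\,\eta_i .$$
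Since $\pd_ih^{p\bar l}=-\Gamma_{ik}^ph^{k\bar l}$, where $\Gamma^p_{ik}$ are the Christoffel symbols of $\n$, for a scalar form we have
\begin{equation}\label{P}
(P\eta)_i=\pd_i(\dv\eta)+h^{k\bar l}\pd_{\bar l}(\pd_k\eta_i-\pd_i\eta_k).
\end{equation}
The completion of the square in the following formula goes back to \cite{S1,JS}.

\begin{lemma}\label{bochner}
For every time dependent $\mathcal E$-valued $(1,0)$-form $\eta$,
$$\Box|\eta|^2=-|\n\eta|^2-|D\eta+T\eta|^2+2\re\langle\eta'-P\eta,\eta\rangle .$$
\end{lemma}

\begin{proof}
Let $s$ be a section of a Hermitian holomorphic bundle and let $\mathsf S$ be the $h$-trace of the curvature of that bundle. Then
\begin{equation}\label{B0}
\Delta|s|^2=2\re\langle h^{k\bar l}\n_k\n_{\bar l}s,s\rangle+|\n s|^2+|\pb s|^2-\langle\mathsf Ss,s\rangle .
\end{equation}
We apply this to $\Lambda^{1,0}M\otimes\mathcal E$. By \eqref{flow} and \eqref{HYM}, the variation of the metrics contributes $-\langle\mathsf S\eta,\eta\rangle-|T\eta|^2$ to $\pd_t|\eta|^2$, the last term coming from $Q$. Therefore
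$$\Box|\eta|^2=-|\n\eta|^2-|D\eta|^2-|T\eta|^2+2\re\langle\eta'-h^{k\bar l}\n_k\n_{\bar l}\eta,\eta\rangle .$$
It remains to note that $\langle h^{k\bar l}\n_k\n_{\bar l}\eta-P\eta,\eta\rangle=\langle D\eta,T\eta\rangle$.
\end{proof}

The next lemma contains the key identity. For $\lambda=0$ it is a complex form of the evolution of the generalized scalar curvature in \cite{S4}. The free parameter $\lambda$ will allow us to bound a time derivative at a fixed point of $M$.

\begin{lemma}\label{harnack} We have:
\begin{itemize}
\item[a)] $\Box L=|T|^2$;
\item[b)] $\langle\gamma'-P\gamma,\xi\rangle=\langle h',T\xi\rangle$ for every $(1,0)$-form $\xi$;
\item[c)] let $\sigma$ be a fixed invariant $(1,0)$-form, $f:=\cI(\dv\sigma)$ and $\eta:=\sigma+\pd f$. Then $f'=\dv\eta$ and $\eta'=P\eta$. Moreover, if $\lambda\in\C$ and $\xi:=\gamma+\lambda\eta$, then
$$\Box\big(|\xi|^2-2\re(\lambda f')\big)=-|\n\xi|^2-|D\xi+T\xi-h'|^2 .$$
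\end{itemize}
\end{lemma}

\begin{proof}
a) As $h$ is pluriclosed, $\pd_{\bar j}T_{ik\bar l}$ is symmetric in $j,l$. It is also skew in $i,k$, so its double trace vanishes. Hence
$$\dv\theta=h^{i\bar j}(\pd_{\bar j}h^{k\bar l})T_{ik\bar l}=-\tfrac12|T|^2 .$$
Thus $\dv\gamma=\frac12(\Delta L+|T|^2)$ is real, and \eqref{gamma} gives $L'=2\dv\gamma$.

b) By \eqref{gamma} we have $T_{ik\bar l}'=\pd_{\bar l}(\pd_i\gamma_k-\pd_k\gamma_i)$. Using $L'=2\dv\gamma$ and \eqref{P} we get
$$\gamma_i'=\pd_i(\dv\gamma)-h^{k\bar l}T'_{ik\bar l}-(h^{k\bar l})'T_{ik\bar l}=(P\gamma)_i+h^{k\bar q}h^{p\bar l}h'_{p\bar q}T_{ik\bar l},$$
which is the claim.

c) By definition $f'=\Delta f+\dv\sigma=\dv\eta$. The form $\pd\eta=\pd\sigma$ is holomorphic by \eqref{structure}, so \eqref{P} gives $P\eta=\pd f'=\eta'$. Differentiating $f'=\dv\eta$ in time we find $\Box f'=-\langle D\eta,h'\rangle$. Together with \eqref{gamma} this yields
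$$2\re\langle h',D\xi\rangle=|h'|^2-2\,\Box\re(\lambda f').$$
By b) and Lemma \ref{bochner},
\begin{align*}
\Box|\xi|^2&=-|\n\xi|^2-|D\xi+T\xi|^2+2\re\langle h',D\xi+T\xi\rangle-2\re\langle h',D\xi\rangle\\
&=-|\n\xi|^2-|D\xi+T\xi-h'|^2+2\,\Box\re(\lambda f').\qedhere
\end{align*}
\end{proof}

The sections $\zeta^a,\sigma^p,Z_p,X_a$ form a smooth frame of $\cQ$. We give weight $-1$ to the $\zeta^a$, weight $0$ to the $\sigma^p$ and $Z_p$, and weight $1$ to the $X_a$. By \eqref{structure} and \eqref{That},
\begin{equation}\label{nil}
\begin{gathered}
\pb\zeta^a=0,\qquad \pb\sigma^p,\ \pb Z_p\in\Span\{\bar\zeta^b\otimes\zeta^a\},\\
\pb X_a\in\Span\{\bar\zeta^b\otimes Z_p,\ \bar\zeta^b\otimes\sigma^p,\ \bar\sigma^p\otimes\zeta^b\},
\end{gathered}
\end{equation}
where $\pb$ is the operator of $\cQ$ and the coefficients are constant. For $j=-1,0,1$ we define
$$U_j:=\sum|s|_G^2,\qquad E_j:=\sum|\n s|^2,$$
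where the sums run over the frame elements $s$ of weight $j$.

\begin{lemma}\label{frame} We have:
\begin{itemize}
\item[a)] $\Box U_{-1}=-E_{-1}$;
\item[b)] $\Box U_0\le-E_0+C\,(U_0U_{-1}E_{-1})^{1/2}$;
\item[c)] $\Box U_1\le-E_1+C\,U_1^{1/2}\big(U_{-1}E_0+U_0E_{-1}+U_{-1}^3\big)^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
For a section $s$ which is constant in time, \eqref{B0} and \eqref{HYM} give
$$\Box|s|^2=-|\n s|^2-|\pb s|^2-2\re\langle h^{k\bar l}\n_k\n_{\bar l}s,s\rangle .$$
A term $\bar\varphi\otimes s_1$ of $\pb s$ contributes to $h^{k\bar l}\n_k\n_{\bar l}s$ a section of norm at most $|\varphi|\,|\n s_1|+|\dv\varphi|\,|s_1|$. We have $\dv\zeta^a=0$ and $|\dv\sigma^p|\le CU_{-1}$, so the three statements follow from \eqref{nil}.
\end{proof}

Let $\n^0$ be the connection on $\cQ$ whose $(0,1)$-part is $\pb$ and whose $(1,0)$-part annihilates the frame. Then $\Upsilon:=\n-\n^0$ is a $(1,0)$-form with values in $\End\cQ$, and $\Upsilon s=\n s$ for every frame element $s$. Let $R^0$ be the $(1,1)$-part of the curvature of $\n^0$. It is obtained by applying $\pd$ to the $(0,1)$-forms in \eqref{nil}. Hence it is a constant combination of the tensors
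\begin{equation}\label{R0}
(\zeta^a\wedge\bar\zeta^b)\otimes X_d^*\otimes\zeta^e ,\end{equation}
where $X_d^*\in\cQ^*$ belongs to the dual frame. The following is a variant of \cite[Prop.~3.3]{JS}.

\begin{lemma}\label{calabi}
We have $|T|\le|\Upsilon|$ and $\Box|\Upsilon|^2\le C\big(|\n R^0|+|T|\,|R^0|\big)|\Upsilon|$.
\end{lemma}

\begin{proof}
The connection $\n^0$ preserves $\Lambda^{1,0}M$. So the second fundamental form of this subbundle is a component of $\Upsilon$, which gives the first claim. By \eqref{HYM} and the second Bianchi identity,
$$\Upsilon_i'=-\n_iS^G=-h^{k\bar l}\big(\n_kR^G_{i\bar l}-T_{ik}^pR^G_{p\bar l}\big).$$
Since $R^G_{i\bar l}=R^0_{i\bar l}-\n_{\bar l}\Upsilon_i$, we get $(\Upsilon'-P\Upsilon)_i=-h^{k\bar l}(\n_kR^0_{i\bar l}-T_{ik}^pR^0_{p\bar l})$. We conclude by Lemma \ref{bochner}.
\end{proof}

\section{The analysis of the flow and the expanding soliton}

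We put $\tau:=1+t$ and $\ell:=\log(2+t)$. We first show that a bound on $U_{-1}$ controls the whole generalized metric.

\begin{lemma}\label{iter}
Let $0<\delta\le\frac12$ and suppose that $U_{-1}\le C\tau^{\delta-1/2}$. Then there is a constant $C_\delta$ such that
$$\tau^{-j/2}U_j+\cI(\tau^{-j/2}E_j)\le C_\delta\,\tau^{3\delta},\qquad j=-1,0,1 .$$
\end{lemma}

\begin{proof}
In this proof the constants may depend on $\delta$. By Lemma \ref{frame}(a) we have $\Box(\tau^{1/2}U_{-1})\le-\tau^{1/2}E_{-1}+C\tau^{\delta-1}$, whence
\begin{equation}\label{it1}
\tau^{1/2}U_{-1}+\cI(\tau^{1/2}E_{-1})\le C\tau^\delta .
\end{equation}
Lemma \ref{frame}(b) gives $\Box U_0\le-E_0+\delta U_0/\tau+C\tau U_{-1}E_{-1}$, so that
$$\Box(\tau^{-\delta}U_0)\le-\tau^{-\delta}E_0+C\tau^{1/2}E_{-1}.$$
By \eqref{it1} we get $\tau^{-\delta}U_0+\cI(\tau^{-\delta}E_0)\le C\tau^\delta$, and therefore
\begin{equation}\label{it2}
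U_0+\cI(E_0)\le C\tau^{2\delta}.
\end{equation}
In the same way Lemma \ref{frame}(c) gives
\begin{align*}
\Box(\tau^{-1/2}U_1)&\le-\tau^{-1/2}E_1+C\tau^{1/2}\big(U_{-1}E_0+U_0E_{-1}+U_{-1}^3\big)\\
&\le-\tau^{-1/2}E_1+C\big(\tau^\delta E_0+\tau^{2\delta}\tau^{1/2}E_{-1}+\tau^{3\delta-1}\big).
\end{align*}
The case $j=1$ now follows from \eqref{it1} and \eqref{it2}.
\end{proof}

Since $\Box U_{-1}\le0$, the lemma applies with $\delta=\frac12$. The Gram matrix of $G$ in our frame has determinant $1$, so both this matrix and its inverse grow at most polynomially. By the regularity theorem of \cite{JS} the solution then exists for all $t\ge0$, as was proved in \cite{FSV}. The restriction of $G$ to $\Lambda^{1,0}M$ is $h^{-1}$, so we also obtain
\begin{equation}\label{L}
|L|\le C\ell .
\end{equation}
This rough bound is enough to show that the base expands everywhere.

\begin{lemma}\label{decay}
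For $t>0$ we have $U_{-1}\le C\ell/\sqrt t$.
\end{lemma}

\begin{proof}
By Lemma \ref{harnack}(a) and \eqref{L} we have $\cI(|T|^2)\le C\ell$. From $\Box L^2=2L|T|^2-2|\pd L|^2$ we then get $\cI(|\pd L|^2)\le C\ell^2$. Therefore $\cI(|\gamma|^2)\le C\ell^2$.

We apply Lemma \ref{harnack}(c) to $\sigma:=\sum_pc^o_p\sigma^p$. Since $\eta'=P\eta$, Lemma \ref{bochner} shows that $|\eta|^2$ and $\cI(|D\eta+T\eta|^2)$ are bounded. Now
$$|f'|=|\dv\eta|\le C\big(|D\eta+T\eta|+|T|\,|\eta|\big),$$
so $\cI(|f'|^2)\le C\ell$. The function $u:=|\gamma+\lambda\eta|^2-2\re(\lambda f')$ satisfies
$$\Box u\le0,\qquad u\le2|\gamma|^2+|f'|^2+C|\lambda|^2 .$$
Hence
$$-2\re(\lambda f')\le u\le\frac{\cI(u)}t\le C\Big(\frac{\ell^2}t+|\lambda|^2\Big),$$
where $C$ does not depend on $\lambda$. At a given point and time we choose $\lambda$ with $|\lambda|=\ell/\sqrt t$ and $\lambda f'\le0$. This gives $|f'|\le C\ell/\sqrt t$, and integrating in time we obtain $|f|\le C\ell\sqrt t$.

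On the other hand $2\re\dv\sigma$ is the $h$-trace of $\Phi(c^o)_{a\bar b}\,\zeta^a\bar\zeta^b$, so $U_{-1}\le C\re\dv\sigma$ by Lemma \ref{inv}(b). As $\Box U_{-1}\le0$, we conclude that
$$tU_{-1}\le\cI(U_{-1})\le C\re f\le C\ell\sqrt t.\qedhere$$
\end{proof}

Thus Lemma \ref{iter} holds for every $\delta\in(0,\frac12]$. We will write $A\lesssim A_1$ if for every $\varepsilon>0$ there is a constant $C_\varepsilon$ with $A\le C_\varepsilon\tau^\varepsilon A_1$. We use the reference metrics and the averaged solution
$$k_t:=h(\sqrt\tau\,I),\qquad \bar h_t:=\av(h_t).$$
We denote by $e_1,\dots,e_n$ the $k_t$-unitary frame $\tau^{-1/4}X_a,\ Z_p$. The brackets of the vector fields $e_i,\bar e_j$ have coefficients $O(\tau^{-1/2})$ in this frame.

\begin{lemma}\label{grad} We have:
\begin{itemize}
\item[a)] $h\lesssim k$ and $k\lesssim h$;
\item[b)] $|T|\lesssim\tau^{-1/2}$, and the functions $h(e_i,\bar e_j)$ have differentials of norm $\lesssim\tau^{-1/2}$;
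\item[c)] $|h-\bar h|_k\lesssim\tau^{-1/4}$.
\end{itemize}
\end{lemma}

\begin{proof}
a) We multiply each frame element of $\cQ$ of weight $j$ by $\tau^{-j/4}$. By Lemma \ref{iter} the Gram matrix of this rescaled frame is $\lesssim1$. Its determinant is still $1$, so its inverse is $\lesssim1$ as well. The claim follows by restricting to $\Lambda^{1,0}M$.

b) By the same bounds, $|\Upsilon|^2\lesssim\sum_j\tau^{-j/2}E_j$. So Lemma \ref{iter} gives $\cI(|\Upsilon|^2)\lesssim1$. Each of the four factors in \eqref{R0} has norm $\lesssim\tau^{-1/4}$, and its $(1,0)$-covariant derivative has norm $\lesssim\tau^{-1/4}|\Upsilon|$. Here we use that $\n_i\bar\zeta^b=0$, and that the Chern connection of $h$ on $\Lambda^{1,0}M$ is the orthogonal projection of that of $G$. Hence $|R^0|\lesssim\tau^{-1}$ and $|\n R^0|\lesssim\tau^{-1}|\Upsilon|$. Lemma \ref{calabi} now gives $\Box(\tau|\Upsilon|^2)\lesssim|\Upsilon|^2$, and therefore
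$$|T|\le|\Upsilon|\lesssim\tau^{-1/2}.$$
For elements $s,s_1$ of the rescaled frame we have $\pd_i\langle s,s_1\rangle=\langle\Upsilon_is,s_1\rangle+\langle s,\n_{\bar i}s_1\rangle$, and $|\pb s_1|\lesssim\tau^{-1/2}$ by \eqref{nil}. So the entries of the Gram matrix have differentials $\lesssim\tau^{-1/2}$. The inverse of the matrix $(h(e_i,\bar e_j))$ is one of its blocks, up to transposition, and the claim follows from a).

c) As $k_t\le\sqrt\tau\,k_0$, the diameter of $(M,k_t)$ is at most $C\tau^{1/4}$. We conclude by b).
\end{proof}

\subsection{The expanding soliton}
By Lemma \ref{inv}(b), the open convex cone $\{c\in\C^r\mid\Phi(c)>0\}$ is not empty. On this cone the function
\begin{equation}\label{concave}
c\longmapsto\log\det\Phi(c)-\tfrac12|c|^2
\end{equation}
is strictly concave, and it tends to $-\infty$ at the boundary and at infinity. Let $c^*$ be its unique maximum point and put $H_*:=\Phi(c^*)$. The critical point equation is
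\begin{equation}\label{crit}
c^*_p=2\tr(H_*^{-1}\Phi^{p*}).
\end{equation}
By \eqref{gamma} and Lemma \ref{inv}(a), a family $h(H_t)$ solves \eqref{flow} exactly when $H'=\Phi(v)$ with $v_p=\tr(H^{-1}\Phi^{p*})$. So \eqref{crit} shows that
$$\hat h_t:=h(\sqrt t\,H_*),\qquad t>0,$$
is a solution of the flow.

For $\lambda>0$ let $\delta_\lambda$ be the automorphism of $N$ which acts by $\lambda^{1/4}$ on $\gv$ and by $\lambda^{1/2}$ on $\gz$. It is holomorphic and
\begin{equation}\label{dil}
\lambda^{-1}\delta_\lambda^*\,h(H)=h(\lambda^{-1/2}H).
\end{equation}
Thus $\hat h_t=t\,(\delta_t^{-1})^*\hat h_1$, that is, $\hat h$ is an expanding soliton on $N$. If we change $h_o$ within its Aeppli class, then $\av(h_o)$ changes by a tensor $\Phi(c)_{a\bar b}\,\zeta^a\bar\zeta^b$. This affects neither the splitting $\gn=\gv\oplus\gz$ nor the metric on $\gz$. Hence $\hat h$ depends only on the Aeppli class of $h_o$.

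We now compare $h_t$ with the soliton. Averaging \eqref{gamma} we find
$$\bar h_t=h(H_t),\qquad H_t=I+\Phi(c(t)),\qquad c_p'=-\int_M\theta(Z_p)\,d\mu,\qquad c(0)=0 .$$
The function $\theta(Z_p)$ is the contraction of $h^{-1}$ with $\iota_{Z_p}T$, and $\av(T)=\hat T$. Replacing $h^{-1}$ by $\bar h^{-1}$ and using Lemmas \ref{inv}(a) and \ref{grad}, we get
\begin{equation}\label{ode}
c_p'=\tr(H^{-1}\Phi^{p*})+\rho_p,\qquad |\rho|\lesssim\tau^{-1/2}\sup_M|h-\bar h|_k\lesssim\tau^{-3/4}.
\end{equation}
For $t\ge1$ we set
$$\hat H:=\sqrt t\,H_*,\qquad y:=c-\sqrt t\,c^*,\qquad W:=H-\hat H=I+\Phi(y).$$
By \eqref{crit} and \eqref{ode} we have $y_p'=\tr((H^{-1}-\hat H^{-1})\Phi^{p*})+\rho_p$. Let $z$ be the projection of $y$ on the real orthogonal complement of $\ker\Phi$. Then $\Phi(z)=W-I$, the norms $|z|$ and $|W-I|$ are comparable, and
\begin{equation}\label{z}
(|z|^2)'=-\tr(H^{-1}W\hat H^{-1}W)-\tr(H^{-1}-\hat H^{-1})+2\re\langle\rho,z\rangle .
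\end{equation}
The first term on the right is $-|H^{-1/2}W\hat H^{-1/2}|^2\le0$ and the second is at most $Ct^{-1/2}$. Hence $(|z|^2)'\lesssim t^{-1/2}+t^{-3/4}|z|$, which gives $|W|\lesssim t^{1/4}$. Together with Lemma \ref{grad}(c) this proves that
\begin{equation}\label{C0}
|h_t-\hat h_t|_{k_t}\lesssim t^{-1/4},\qquad t\geq 1.
\end{equation}
In particular $h_t$ and $\bar h_t$ are uniformly equivalent to $k_t$. We can now improve Lemma \ref{grad}(c) considerably.

\begin{lemma}\label{exp}
There is $\kappa>0$ such that $\|h_t-\bar h_t\|_{C^j(M,h_o)}\le C_je^{-\kappa\sqrt t}$ for every $j\ge0$.
\end{lemma}

\begin{proof}
We compute in the frame $e_i$ and take norms with respect to $k_t$. Let $w$ be the Hermitian matrix of $h-\bar h$. It has zero mean, and it tends to $0$ uniformly.

The matrix of $\cK(h)$ is the sum of $h^{k\bar l}e_k\bar e_l(h_{i\bar j})$ and of a quadratic form in the first derivatives of the $h_{i\bar j}$ and in the structure constants of the frame. The coefficients of this quadratic form depend smoothly on $(h_{i\bar j})$. Therefore
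$$\cK(h)-\cK(\bar h)=h^{k\bar l}e_k\bar e_l(w)+O\big(|dw|^2+\tau^{-1/2}|dw|+\tau^{-1}|w|\big).$$
The invariant tensors $\cK(\bar h)$ and $\bar h'$ are $L^2(\mu)$-orthogonal to $w$, and the time dependence of the frame contributes $O(\tau^{-1}|w|)$ to $w'$. We integrate by parts, noting that $|\pd w|=|\pb w|$ because $w$ is Hermitian. For some $\kappa_1>0$ we obtain
$$\frac d{dt}\int_M|w|^2d\mu\le\int_M\Big(-2\kappa_1|dw|^2+C\big(|w||dw|^2+\tau^{-1/2}|w||dw|+\tau^{-1}|w|^2\big)\Big)d\mu .$$
For large $t$ the integrand is at most $-\kappa_1|dw|^2+C\tau^{-1}|w|^2$. Since $k_t\le\sqrt\tau\,k_0$, the Poincar\'e inequality of $k_0$ gives
$$\int_M|w|^2d\mu\le C\sqrt\tau\int_M|dw|^2d\mu .$$
So for large $t$ we have $\frac d{dt}\int|w|^2\le-\kappa_2\tau^{-1/2}\int|w|^2$ with $\kappa_2>0$, and hence $\int|w|^2\le Ce^{-2\kappa_2\sqrt t}$.

By interpolation it is now enough to show that every $C^j$ norm of $h_t$ grows at most polynomially. For $j\le1$ this follows from Lemma \ref{grad}. Near a point $(x,t)$ we take a chart from a fixed finite atlas and change coordinates linearly so that $k_t(x)$ is the identity. We then magnify a parabolic cylinder of radius $\tau^{-K}$ to unit size. If the fixed exponent $K$ is large, the rescaled solution is uniformly equivalent to the Euclidean metric and has bounded first space derivatives. Each component solves the uniformly parabolic equation
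$$h'_{i\bar j}-h^{k\bar l}\pd_k\pd_{\bar l}h_{i\bar j}=h^{-1}*h^{-1}*\pd h*\pb h ,$$
whose right-hand side is bounded. The interior Krylov--Safonov, $L^p$ and Schauder estimates (see \cite{Li}), applied in this order, bound all its derivatives. Scaling back gives the claim.
\end{proof}

We return to \eqref{z}. By \eqref{ode} and Lemma \ref{exp}, $\rho$ decays faster than any power of $t$. Moreover $H$ and $\hat H$ are comparable to $\sqrt t\,I$, and $H^{-1}-\hat H^{-1}=-H^{-1}W\hat H^{-1}$. Hence, for some $\kappa_3>0$,
$$t\,(|z|^2)'\le-\kappa_3|W|^2+C\,(|W|+1).$$
The right-hand side is negative when $|z|$ is large, so $W$ is bounded. We have now proved the first two parts of our main result.

\begin{theorem}\label{Main}
Let $M=\Gamma\backslash N$ be a compact nilmanifold, not a torus, with an invariant complex structure. Let $h_o$ be any pluriclosed metric on $M$ and let $h_t$, $t\in[0,\infty)$, be the pluriclosed flow starting at $h_o$. Let $\hat h_t=h(\sqrt t\,H_*)$ be the expanding soliton determined through \eqref{concave} by the Aeppli class of $h_o$. Then:
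\begin{itemize}
\item[i)] the average of $h_t$ is an invariant metric $h(H_t)$, and there is $\kappa>0$ such that
$$\|h_t-h(H_t)\|_{C^j(M,h_o)}\le C_j\,e^{-\kappa\sqrt t}\qquad\text{for all }j\ge0;$$
\item[ii)] the matrix $H_t-\sqrt t\,H_*$ is bounded;
\item[iii)] on the universal cover, the rescaled solutions $\lambda^{-1}\delta_\lambda^*h_{\lambda t}$ converge to $\hat h_t$ as $\lambda\to\infty$. The convergence holds with all derivatives, uniformly on $N\times[t_1,t_2]$ for any $0<t_1<t_2$. In particular the Riemannian curvature of $h_t$ is bounded by $C/t$.
\end{itemize}
\end{theorem}

\begin{proof}
Only iii) remains. By \eqref{dil} and ii) we have
$$\lambda^{-1}\delta_\lambda^*h(H_{\lambda t})=h(\lambda^{-1/2}H_{\lambda t})\longrightarrow h(\sqrt t\,H_*).$$
The rescaling multiplies the components of $h_{\lambda t}-h(H_{\lambda t})$ in an invariant frame, and their derivatives along invariant vector fields, by powers of $\lambda$. These terms therefore tend to zero by i). The time derivatives are controlled by \eqref{flow}. The curvature bound is the case $t=1$, since $\hat h_1$ is homogeneous.
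\end{proof}

We can also describe the collapse of $M$ itself. We regard $H_*$ as a flat K\"ahler metric on the base $B$.

\begin{proposition}\label{GH}
As $t\to\infty$, the spaces $(M,h_t/\sqrt t)$ converge to $(B,H_*)$ in the Gromov--Hausdorff sense, and the spaces $(M,h_t/t)$ converge to a point.
\end{proposition}

\begin{proof}
By \eqref{C0}, the identity map between $(M,h_t)$ and $(M,\hat h_t)$ has bi-Lipschitz constant tending to $1$. The projection $(M,\hat h_t/\sqrt t)\to(B,H_*)$ is a Riemannian submersion whose fibers have diameter $O(t^{-1/4})$. This proves the first statement, and the second one follows from it.
\end{proof}

\begin{remark}
Since $H_t-\sqrt t\,H_*\in I+\Phi(\C^r)$, the bounded error in Theorem \ref{Main}(ii) does not tend to zero when $I\notin\Phi(\C^r)$. We also point out the limits of the method. The flatness of the base is essential in Lemma \ref{frame}, and \eqref{HYM} is special to the pluriclosed flow. Our argument does not cover torus bundles over other Calabi--Yau manifolds, nor the other Hermitian curvature flows.
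\end{remark}

\subsection{Example}
A primary Kodaira surface is a nilmanifold with an invariant complex structure, and every secondary one is a quotient of a primary one by a finite free action (see \cite{H}). Here $m=r=1$ and $d\sigma=-\phi\,\zeta\wedge\bar\zeta$ with $\phi\in\C\setminus\{0\}$. Equation \eqref{crit} gives $c^*=2\bar\phi/H_*$, so that $H_*=2|\phi|$ and
$$\hat h_t=2|\phi|\sqrt t\;\zeta\bar\zeta+\sigma\bar\sigma .$$
Thus on a primary Kodaira surface every pluriclosed flow is asymptotic to one of these solutions, and $(M,h_t/\sqrt t)$ converges to the base elliptic curve with a flat metric. The flow commutes with finite coverings. Hence on every Kodaira surface, and for every initial pluriclosed metric, $(M,h_t/t)$ converges to a point and the blow-down of the flow on the universal cover is the soliton above. This is the behaviour expected in \cite{S2,GJS}.

\end{document}
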